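# Supersingular representations of GL₂(F) from formal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berger proved that the representation of the Borel subgroup which Colmez attaches to an irreducible two-dimensional mod $p$ representation of $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ is the restriction of a supersingular representation. We generalize the construction to every finite extension $F/\mathbf Q_p$ and prove that it always extends to an admissible representation of $\mathrm{GL}_2(F)$. This representation has supersingular socle and Gelfand–Kirillov dimension $[F:\mathbf Q_p]$. It contains the predicted regular Serre weights and recovers the tensor induction of the Galois representation. The construction is local and needs no hypothesis on $p$, ramification or genericity.

## 1. Introduction

Representations have coefficients in $k=\overline{\mathbf F}_p$. Let $F/\mathbf Q_p$ have degree $d=ef$, uniformizer $\varpi$ and residue field of order $q=p^f$. Put $G=\mathrm{GL}_2(F)$ and $K(n)=1+p^nM_2(\mathcal O_F)$. Let $B$ be the upper triangular subgroup, $P(F)=\begin{pmatrix}F^\times&F\\0&1\end{pmatrix}$ and $n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}$. Class field theory matches uniformizers with geometric Frobenius elements, and $\omega$ is the mod $p$ cyclotomic character. Throughout, $\rho:\mathrm{Gal}(\overline F/F)\to\mathrm{GL}_2(k)$ is continuous and irreducible.

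### Previous results

For $F=\mathbf Q_p$, Theorem A of [Be] gives an isomorphism of $B$-representations
$$\Big(\varprojlim_\psi \mathrm D^\sharp(\rho(r,\chi))\Big)^*\simeq\pi(r,0,\chi).$$
See also Colmez [Co]. Berger and Vienney [BV] later classified the irreducible representations of $B$ with a central character, again for $\mathbf Q_p$.

For $F\ne\mathbf Q_p$, admissible supersingular representations have been obtained in two ways.

* Local constructions [Pa, BP] use non-canonical choices inside injective envelopes. They do not single out one representation for a given $\rho$.
* Representations in the cohomology of Shimura curves are known, under various hypotheses, to have Gelfand–Kirillov dimension $d$ [BHHMS1, So, Zh] and finite length [DLLM]. For unramified $F$ and generic $\rho$, their $(\varphi,\Gamma)$-modules give the tensor induction of $\rho$ [BHHMS2, BHHMS3]. According to [B+], none of them is known to depend only on $\rho$.

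The closest analogue of Theorem A that I know is in Breuil–Herzig–Hu–Kozioł–Morra–Schraen–Shin [B+]. For $F$ unramified quadratic and $p>2$, they attach to $\rho$ an infinite-dimensional smooth representation of $P(F)$. They hope, but do not prove, that it is the restriction of the supersingular part of the global representation.

### The new result

Let $E/F$ be the unramified quadratic extension, with conjugation $a\mapsto\bar a$, norm $N$ and norm-one group $E^1$. Then $\rho$ is induced from a character $\xi$ of $E^\times$. This character is nontrivial on the subgroup $\Delta\subset E^1$ of order $q+1$.

In §2 we construct a formal $p$-divisible group $X/k$ of dimension $d$ and height $2d$, with an $\mathcal O_E$-action and a hermitian self-duality. Its universal cover is $V=\operatorname{Spf}R$, where $R=k[[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]]$. It carries a pairing $\langle\ ,\ \rangle:V\times V\to\mu_{p^\infty}$. Put
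$$S=H^d_{(x_1,\dots,x_d)}(R),\qquad \mu_b(v)=\langle bv/2,v\rangle\in R^\times\quad(b\in F).$$
For $a\in E^\times$, let $t(a)$ denote pullback by $v\mapsto av$, on $R$ and on $S$. Put $\xi'=\xi\cdot c^{\operatorname{val}}$, where $c\in k^\times$ is a normalizing constant, defined in (7), that depends only on $F$. Define
$$\Omega(\rho)=\{s:F^\times\to S\ \mid\ s(N(a)y)=\xi'(a)\,t(a)s(y)\ \text{ for all }a\in E^\times\}.$$
The centre of $B$ acts by $\omega^{-1}\det\rho$, and $P(F)$ acts by
$$(n(b)s)(y)=\mu_{yb}\,s(y),\qquad(\operatorname{diag}(y_0,1)s)(y)=s(yy_0).$$
By local duality $S^*=\varprojlim_\psi k[[x_1,\dots,x_d]]\,dx$, where $\psi$ is the trace of $[p]$. So $\Omega(\rho)$ is a $d$-variable version of Colmez's construction.

We need three more definitions.

*Weights.* Let $\tau_i=\tau_0^{p^i}$, for $i\in\mathbf Z/2f$, be the homomorphisms $\mathcal O_E\to k$. Suppose that $\mathbf Z/2f=J\sqcup(J+f)$ and
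$$\xi|_{\mathcal O_E^\times}=(\kappa\circ N)\prod_{j\in J}\tau_j^{\,r_j+\alpha_j}\tau_{j+f}^{\,e-\alpha_j},\qquad 1\le\alpha_j\le e,\quad0\le r_j\le p-1,\tag{1}$$
for a character $\kappa$ of $\mathcal O_F^\times$. Then $(\kappa\circ\det)\otimes\bigotimes_{j\in J}(\mathrm{Sym}^{r_j}k^2)^{\tau_j}$ is a *Serre weight of $\rho$* [BDJ, Sche]. It is *regular* if all $r_j\le p-2$.

*A Whittaker functor.* For a smooth representation $\pi$ of $P(F)$, put $\mathrm{Wh}(\pi)=\varinjlim_{\mathfrak c}\pi^{n(\mathfrak c)}$. Here $\mathfrak c$ runs over the $\mathbf Z_p$-lattices in $\ker\operatorname{tr}_{F/\mathbf Q_p}$, and the transition maps are sums over cosets. Using the trace on the unipotent group, $\mathrm{Wh}(\pi)$ is a representation of $P(\mathbf Q_p)$. For $F=\mathbf Q_p$ it is $\pi$.

*Colmez's model.* Let an element $g$ of the Weil group $\mathcal W$ of $\mathbf Q_p$ act $k$-linearly on $\mathbf C=\mathbf C_p^\flat$, by its usual action composed with $\mathrm{Frob}^{-\deg g}$. Let $\operatorname{rec}:\mathcal W\to\mathbf Q_p^\times$ be the reciprocity map and $H$ its kernel. Then $g\varepsilon=\varepsilon^{\operatorname{rec}g}$ for $\varepsilon=(\zeta_{p^n})_n$, and $H$ is the absolute Galois group of $\mathcal K=k(((\varepsilon-1)^{1/p^\infty}))$. For a finite-dimensional smooth representation $W$ of $\mathcal W$, put
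$$\mathrm{Kir}(W)=(W\otimes_k\mathbf C/\mathfrak m_{\mathbf C})^H,$$
where $n(b)$ acts by $\varepsilon^b$ and $\operatorname{diag}(\operatorname{rec}g,1)$ acts by $g$. This is Colmez's $\widetilde{\mathrm D}/\widetilde{\mathrm D}^{++}$, the dual form of his $\varprojlim_\psi\mathrm D^\sharp$ construction [Co].

**Theorem.** *For every $p$, $F$ and $\rho$, the action of $B$ on $\Omega(\rho)$ extends to a smooth representation $\Pi(\rho)$ of $G$. Its isomorphism class depends only on $\rho$, and it has the following properties.*

1. *$\Pi(\rho)$ is admissible of Gelfand–Kirillov dimension $d$. That is, $p^{-dn}\dim\Pi(\rho)^{K(n)}$ lies between two positive constants for $n\geq1$.*
2. *Every irreducible subrepresentation of $\Pi(\rho)$ is supersingular.*
3. *Every regular Serre weight of $\rho$ occurs in the $\mathrm{GL}_2(\mathcal O_F)$-socle of $\Pi(\rho)$.*
4. *$\mathrm{Wh}(\Pi(\rho))\simeq\mathrm{Kir}(\nu\otimes\mathrm{Ind}_F^{\otimes\mathbf Q_p}\rho)$, where $\nu$ is $\omega^{1-d}$ times an unramified character independent of $\rho$.*
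5. *If $F=\mathbf Q_p$, then $\Pi(\rho(r,\chi))\simeq\pi(r,0,\chi)$.*

Thus for $F=\mathbf Q_p$ we recover the representations of Theorem A. For $F\neq\mathbf Q_p$, I do not prove that $\Pi(\rho)$ is irreducible or that it has no other weights. Nor do I compare it with the global representations or with that of [B+].

The action of $G$ comes from a Weil representation in characteristic $p$. Shin [Sh] introduced such representations for $p$-divisible groups and proposed a mod $p$ theta correspondence. We prove directly what we need about them. The passage from $\xi$ to $\Pi(\rho)$ imitates the classical dihedral construction [JL, §1]. The argument in §5 uses Mumford's theory of theta groups [Mu], and the use of divisors on the Fargues–Fontaine curve follows [Fa, BHHMS3].

## 2. The formal group

### Dieudonné modules

Write $M=\mathcal O_E\otimes_{\mathbf Z_p}W(k)=\prod_{i\in\mathbf Z/2f}M_i$, where $M_i$ corresponds to $\tau_i$. Let $\sigma$ be the Frobenius of $W(k)$. A *signature* is a family of integers $\alpha_i\ge0$ with $\alpha_i+\alpha_{i+f}=e$.

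Conjugation exchanges $M_i$ and $M_{i+f}$. So we can choose $\beta\in M$ with $\beta\bar\beta=p$ and $\operatorname{val}\beta_i=\alpha_i$. The operators $\mathsf V=\beta\sigma^{-1}$ and $\mathsf F=p\mathsf V^{-1}$ make $M$ the covariant Dieudonné module of a $p$-divisible group $X$ with $\mathcal O_E$-action. We have
$$\mathsf VM_{i+1}=\varpi^{\alpha_i}M_i,\qquad\operatorname{Lie}X=\bigoplus_i M_i/\varpi^{\alpha_i},\qquad\mathsf V^{2f}M=p^fM.$$
Hence $X=\operatorname{Spf}k[[x_1,\dots,x_d]]$, and
$$\mathcal O(X[p^n])=k[x_1,\dots,x_d]/(x_i^{p^{2n}})\qquad\text{if }f\mid n.\tag{2}$$

Let $\mathfrak d\in F$ generate the different. The perfect form $\operatorname{tr}(\mathfrak d^{-1}m\bar m')$ on $M$ gives a conjugate-linear isomorphism $X\simeq X^\vee$. Since $\operatorname{End}_{\mathcal O_E}X=\mathcal O_E$, the resulting Cartier pairing differs from its transpose by an element of $E^1$. By Hilbert 90 we may rescale it by a unit to make it symmetric.

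Let $V=\varprojlim_pX$, and let $T=\varprojlim X[p^n]\subset V$. Then $V=\bigcup p^{-n}T$. The pairing on $T$ extends $\mathbf Q_p$-bilinearly to $V$, with values in the universal cover of $\mu_{p^\infty}$. Projecting to $\mu_{p^\infty}$ gives a pairing with
$$\langle v,w\rangle=\langle w,v\rangle,\qquad\langle av,w\rangle=\langle v,\bar aw\rangle.$$
It puts $p^{-m}T/p^nT$ and $p^{-n}T/p^mT$ in Cartier duality. In particular $Q_n=p^{-n}T/p^nT\simeq X[p^{2n}]$ is self-dual.

We have $\langle av,v\rangle=\mu_{a+\bar a}(v)$, and the trace $\mathcal O_E\to\mathcal O_F$ is onto. Therefore
$$\mu_b=1\text{ on }p^{-n}T\qquad\text{for }b\in p^{2n}\mathcal O_F.\tag{3}$$

Any two groups $X$ as above are $E$-linearly isogenous, because rank-one $E$-isocrystals over $k$ are classified by their degree. Under such an isogeny the pairings on $V$ differ by a factor in $F^\times$.

**Convention.** Statements about points of group schemes refer to points with values in arbitrary $k$-algebras, after extending scalars. We often use that, for a finite commutative group scheme $Q$, the coefficients of the universal character span $\mathcal O(Q)$. We abbreviate this as "characters span".

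### The curve

We use the following facts from [FF], [SW, Theorem A] and [BBM, §5.3]. Let $C/k$ be a complete algebraically closed nonarchimedean field, and let $\mathcal X$ be its Fargues–Fontaine curve over $\mathbf Q_p$.

* The curve $\mathcal X_E=\mathcal X\otimes E$ is integral and has $H^0(\mathcal O)=E$. Its line bundles are classified by their degree, and its closed points have degree one.
* The $\mathcal O_C$-points of the universal cover of a $p$-divisible group over $k$ are the sections of the bundle attached to its isocrystal. This is functorial in $C/k$ and compatible with Cartier duality. For $\mu_{p^\infty}$ it gives $\log:1+\mathfrak m_C\simeq H^0(\mathcal X,\mathcal O(1))$.

Thus $V(\mathcal O_C)=H^0(\mathcal X_E,\mathcal L)$ for a line bundle $\mathcal L$ of degree $d$. The pairing becomes $\operatorname{tr}_{E/\mathbf Q_p}(v\bar w)$, for an isomorphism of $\mathcal L\otimes\bar{\mathcal L}$ with the pullback of $\mathcal O_{\mathcal X}(1)$. By symmetry $v\bar v\in F\otimes H^0(\mathcal X,\mathcal O(1))$, and
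$$\log\mu_b(v)=\operatorname{tr}_{F/\mathbf Q_p}(b\,v\bar v).\tag{4}$$

### Local cohomology

The ring $R$ is the completed union of the power series rings $R_j=\mathcal O(V/p^jT)$, and it is flat over each of them. The ideal $I_n\subset R$ of $p^{-n}T$ is generated by the maximal ideal of $R_{-n}$. So the local cohomology of $R$ vanishes outside degree $d$, and $S=R\otimes_{R_{-n}}H^d_{\mathfrak m}(R_{-n})$.

Let $\delta_n$ generate the socle of $H^d_{\mathfrak m}(R_{-n})$. By flatness, $S[I_n]$ is free over $\mathcal O(p^{-n}T)$ with basis $\delta_n$. Translations by $p^{-n}T$ fix $\delta_n$. The transformation law for local cohomology classes gives
$$t(u)\delta_n=\det(u\mid\operatorname{Lie}X)^{-1}\delta_n=\prod_i\tau_i(u)^{-\alpha_i}\,\delta_n\qquad(u\in\mathcal O_E^\times).\tag{5}$$

**Lemma 1.** *Let $b_1,\dots,b_d$ be a basis of a $\mathbf Z_p$-lattice $\mathfrak b\subset F$, and put $Y_i=\mu_{b_i}-1$. The ideal $(Y_1,\dots,Y_d)$ contains some $I_n$. The space $S^{\mathfrak b}$ of vectors fixed by all $\mu_b$ with $b\in\mathfrak b$ is free over $R/(Y_1,\dots,Y_d)$, with basis the $E^1$-invariant class $[1/(Y_1\cdots Y_d)]$.*

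*Proof.* The $Y_i$ lie in the maximal ideal of $R$, which is the radical of $I_0$. Suppose a prime $\mathfrak p$ contains the $Y_i$ but not $I_0$. In a valuation ring dominating $R/\mathfrak p$, the ideal $I_0$ generates a nonzero proper principal ideal $(z)$. Pass to the rank-one subquotient in which $z$ is a pseudo-uniformizer, and then to a completed algebraic closure $C$.

We obtain a nonzero $v\in V(\mathcal O_C)$ with $\mu_{b_i}(v)=1$ for all $i$. By (4), $v\bar v=0$. This is impossible because $\mathcal X_E$ is integral. So $(Y_1,\dots,Y_d)$ and $I_0$ have the same radical, which proves the first claim.

Now view $R$ as a module over $\Lambda=k[[\mathfrak b]]=k[[Y_1,\dots,Y_d]]$. Its local cohomology is $S$, concentrated in degree $d$. Hence
$$\operatorname{Hom}_\Lambda(k,S)=\operatorname{Ext}^d_\Lambda(k,R)=R/(Y_1,\dots,Y_d),$$
with the stated generator. The generator is $E^1$-invariant because $E^1$ fixes every $\mu_b$. ∎

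## 3. The action of G

For $z=(z_1,z_2)\in V^2$, the formula
$$(U(z)\phi)(v)=\langle z_1,v-z_2/2\rangle\,\phi(v-z_2)$$
defines an operator on functions, and hence on $S$. These operators satisfy
$$U(z)U(z')=\langle z_1,z_2'/2\rangle\langle z_1',z_2/2\rangle^{-1}U(z+z').\tag{6}$$

For $n\geq0$, let $S_n\subset S$ be the space fixed by $U(v,0)$ and $U(0,v)$ for all $v\in p^nT$. The first condition says that a vector is killed by $I_n$. The second is invariance under translations. Hence $S_n=\mathcal O(Q_n)\delta_n$, and $S=\bigcup S_n$.

An endomorphism of $S_n$ commuting with $U(z)$ for all $z\in(p^{-n}T)^2$ is a scalar. Indeed, it is $\mathcal O(Q_n)$-linear because characters span, so it is multiplication by a translation-invariant function. Consequently an endomorphism of $S$ commuting with all $U(z)$ is a scalar.

Say that $\Xi\in\mathrm{GL}(S)$ *lifts* $g\in\mathrm{GL}_2(E)$ if $\Xi U(z)\Xi^{-1}=U(gz)$ for all $z$. Lifts are unique up to scalars. In particular, *a matrix has at most one locally unipotent lift*.

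Substitution shows that $t(a)$ lifts $\operatorname{diag}(\bar a,a^{-1})$, and that multiplication by $\mu_b$ lifts $n(b)$. The latter operator is locally unipotent, and we denote it by $n(b)$ too.

**Lemma 2.** *The matrix $\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ has a lift $\mathcal F$, which preserves every $S_n$.*

*Proof.* The finite-dimensional Hopf algebra $\mathcal O(Q_n)$ has a nonzero translation-invariant functional $\int$, and the form $\int\phi\phi'$ is perfect (Larson–Sweedler). By self-duality of $Q_n$, the formula
$$(\mathcal F_n\phi)(v)=\int\langle v,u\rangle\phi(u)\,du$$
defines an automorphism of $S_n$. The substitution $u\mapsto u+z_2$ gives $\mathcal F_nU(z_1,z_2)=U(z_2,-z_1)\mathcal F_n$ for $z\in(p^{-n}T)^2$.

It follows that $\mathcal F_{n+1}$ preserves $S_n$ and restricts to a nonzero multiple of $\mathcal F_n$. After successive rescaling, the $\mathcal F_n$ glue. ∎

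Put $n^-(b)=\mathcal Fn(-b)\mathcal F^{-1}$. This is the locally unipotent lift of $\begin{pmatrix}1&0\\b&1\end{pmatrix}$.

**Proposition 3.** *The operators $n(b)$ and $n^-(b)$ define an action of $\mathrm{SL}_2(F)$ on $S$. Conjugation by $t(a)$ induces conjugation by $\operatorname{diag}(Na,1)$ on $\mathrm{SL}_2(F)$. The matrix $\operatorname{diag}(b,b^{-1})$ acts by $\lambda(b)t(b)$ for a character $\lambda$ of $F^\times$.*

*Proof.* Put $w(b)=n(b)n^-(-1/b)n(b)$ and $h(b)=w(b)w(1)^{-1}$. Note that $w(-b)=w(b)^{-1}$. By Steinberg's presentation [St, §6], we must check three things:

* $n$ and $n^-$ are additive;
* $w(b)n(b')w(b)^{-1}=n^-(-b'/b^2)$;
* $h$ is multiplicative.

The corresponding relations for the opposite root then follow by conjugating with $\mathcal F$.

Additivity is clear. Every formula for conjugating $n(b')$ or $n^-(b')$ by $w(b)$, $\mathcal F$ or $t(a)$ holds as it does for matrices, by uniqueness of locally unipotent lifts.

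By uniqueness up to scalars, $h(b)=\lambda(b)t(b)$ for some function $\lambda$. So $h(b)$ commutes with $t(a)$. On the other hand $t(a)w(b)t(a)^{-1}=w(bNa)$. Together these give $h(b)=h(bNa)h(Na)^{-1}$, that is,
$$\lambda(bNa)=\lambda(b)\lambda(Na).$$
Next, $w(b)w(-1)w(b)^{-1}=w(-b^2)$ gives $h(b)h(-b)=h(-b^2)$. Since $-1$ is a norm, we get $\lambda(b)^2=\lambda(b^2)$. The norms have index two in $F^\times$, so these two identities show that $\lambda$ is multiplicative. ∎

The line $S_0=k\delta_0$ is fixed by $n(\mathcal O_F)$ and stable under $\mathcal F$. So $\mathrm{SL}_2(\mathcal O_F)$ fixes $\delta_0$. By (5), $\lambda(u)=\prod_{i=0}^{f-1}\tau_i(u)^e=\omega(u)$ for units $u$. Let $\eta=(-1)^{\operatorname{val}}$, and define $c\in k^\times$ by
$$\lambda=\eta\,\omega\,c^{\operatorname{val}}.\tag{7}$$

Let $G^+=\{g\in G:\det g\in NE^\times\}$, a subgroup of index two. Put
$$\Theta=\{s\in S:\ t(a)s=\xi(a)^{-1}s\ \text{ for all }a\in E^1\}.$$
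By Proposition 3, $\Theta$ becomes a representation of $G^+$ if $\operatorname{diag}(Na,1)$ acts by $\xi'(a)t(a)$. Define
$$\Pi(\rho)=\operatorname{Ind}_{G^+}^G\Theta.$$

A scalar matrix $z=\operatorname{diag}(z^2,1)\operatorname{diag}(z^{-1},z)$ acts by $\xi'(z)/\lambda(z)=(\xi\eta\omega^{-1})(z)$. This equals $(\omega^{-1}\det\rho)(z)$. Restricting functions on $G$ to the matrices $\operatorname{diag}(y,1)$ therefore gives
$$\Pi(\rho)|_B=\Omega(\rho).$$

*Independence of choices.* Changing $X$ only rescales the pairing by some $b_0\in F^\times$. This replaces $n(b)$ and $n^-(b)$ by $n(b_0b)$ and $n^-(b/b_0)$, and leaves $t(a)$ unchanged. So the action is conjugated by $\operatorname{diag}(b_0,1)$, which changes neither $\lambda$ nor the induced representation. Replacing $\xi$ by its conjugate amounts to conjugating the $\mathcal O_E$-action on $X$, which is another change of $X$. Thus $\Pi(\rho)$ depends only on $\rho$.

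*Smoothness and admissibility.* Choose $m_0$ such that the ideal of Lemma 1 for $\mathfrak b=\mathcal O_F$ contains $I_{m_0}$. We claim that, for $m\ge1$,
$$\Theta\cap S_m\ \subset\ \Theta^{K(2m)}\ \subset\ \Theta\cap S_{m+m_0}.\tag{8}$$

By (3), $n(p^{2m}\mathcal O_F)$ acts trivially on $S_m$. By Lemma 2, so does $n^-(p^{2m}\mathcal O_F)$. By (5), so does $t(1+p^{2m}\mathcal O_E)$. The first inclusion now follows from the Iwahori decomposition of $K(2m)$.

Conversely, a vector fixed by $n(p^{2m}\mathcal O_F)$ is killed by $t(p^m)I_{m_0}=I_{m+m_0}$. So it is fixed by $U(v,0)$ for $v\in p^{m+m_0}T$. Conjugating by $\mathcal F$ gives the same implication for $n^-$ and $U(0,v)$. This proves (8).

Since the $S_m$ are finite-dimensional and exhaust $S$, the representation $\Pi(\rho)$ is smooth and admissible.

## 4. Supersingularity

By [BL], an irreducible non-supersingular representation with a central character is a character, a twist of the Steinberg representation, or a principal series.

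In the last two cases it contains a twist of $C_c^\infty(F,k)$ as a $B$-subrepresentation. The characteristic function of $\mathcal O_F$ is then an $n(\mathcal O_F)$-fixed eigenvector, with nonzero eigenvalue, of
$$\mathcal U=\sum_{b\in\mathcal O_F/p^2}n(b)\operatorname{diag}(p^2,1).$$
We show that $\mathcal U$ is locally nilpotent on $\Omega(\rho)^{n(\mathcal O_F)}$.

Let $s$ be in this space, fix $y$, and put $\mathfrak b=y\mathcal O_F$. Then $s(y)\in\Theta\cap S^{\mathfrak b}$. On this value, $\mathcal U$ acts by a multiple of the endomorphism $u=\sum_{b\in\mathfrak b/p^2\mathfrak b}\mu_b\,t(p)$ of $S^{\mathfrak b}$.

By Lemma 1, $s(y)=\phi s_0$ with $\phi\in R$ and $s_0\in S^{\mathfrak b}$ fixed by $E^1$. After projecting, we may assume that $\Delta$ acts on $\phi$ by the nontrivial character $\xi^{-1}$. Then $\phi(0)=0$, so $t(p^n)\phi\to0$ in $R$. Since $S^{\mathfrak b}$ is killed by an open ideal,
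$$u^n(\phi s_0)=(t(p^n)\phi)\cdot u^ns_0=0\qquad\text{for }n\gg0.$$
As $s$ is determined by $s(1)$ and $s(\varpi)$, this proves local nilpotence.

To exclude characters, we show that $S^{n(F)}=0$. This space is killed by $I_{m_0}$ and is stable under $t(p^{-1})$. So it is killed by $I_n$ for all $n\in\mathbf Z$, and is therefore fixed by all $U(v,0)$. A nonzero vector in it is also fixed by $U(0,v')$ for all $v'$ in some $p^lT$. By (6), $p^lT$ would then be orthogonal to $V$, which is false. This proves part 2 of the Theorem.

## 5. Gelfand–Kirillov dimension

The restriction $\Pi(\rho)|_{G^+}$ is the sum of $\Theta$ and its conjugate by $\operatorname{diag}(\varpi,1)$. The conjugate of $K(n)$ lies between $K(n+1)$ and $K(n-1)$. By (8) and monotonicity, it suffices to bound $p^{-2dm}\dim(\Theta\cap S_m)$ above and below for large $m$ divisible by $f$.

### Lower bound

By (2), $\mathcal O(Q_m)=k[x_1,\dots,x_d]/(x_i^{p^{4m}})$. Choose the $x_i$ to be $\Delta$-eigenvectors. Their characters are among the $\tau_j|_\Delta$, which are faithful. Counting monomials shows that every $\Delta$-eigenspace of $S_m$ has dimension at least $\lfloor p^{4m}/(q+1)\rfloor p^{4m(d-1)}$.

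The pro-$p$ part of $E^1$ acts on $S_m$ through a group of order at most $p^{2dm}$. A representation $W$ of a finite $p$-group $\Gamma$ satisfies $\dim W^\Gamma\ge\dim W/|\Gamma|$. This gives the lower bound. In particular $\Pi(\rho)$ is infinite-dimensional.

### Upper bound

Choose $\theta\in\mathcal O_E$ such that $\iota=\theta-\bar\theta$ is a unit. Put $(v|w)=\langle\theta v,w\rangle$, so that $(v|w)/(w|v)=\langle\iota v,w\rangle$. Define
$$\mathcal M=\{\phi\in\mathcal O(Q_m):\ \phi(v+u)=(v|u)\phi(v)\ \text{ for all }u\in T/p^mT\}.$$
By descent along $Q_m\to X[p^m]$, this is a free module of rank one over $\mathcal O(X[p^m])$. It is generated by a unit $\phi_0$ of $\mathcal O(Q_m)$. It has dimension $p^{2dm}$ and is stable under $E^1$.

**Step 1: $\mathcal O(Q_m)\simeq\operatorname{End}_k(\mathcal M)$ as $E^1$-representations.**

The operators $(D_u\phi)(v)=(u|v)^{-1}\phi(v+u)$, for $u\in Q_m$, give a projective representation on $\mathcal M$. For $u\in T$, the operator $D_u$ is multiplication by $\langle\iota v,u\rangle$, and these characters span $\mathcal O(X[p^m])$.

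An invariant subspace therefore has the form $\mathfrak a\mathcal M$ for a translation-invariant ideal $\mathfrak a$. Such an ideal is zero or the unit ideal. By Burnside's theorem, the coefficients of the $D_u$ span $\operatorname{End}_k(\mathcal M)$.

So the equivariant map $A\mapsto(u\mapsto\operatorname{tr}(AD_u))$ from $\operatorname{End}_k(\mathcal M)$ to $\mathcal O(Q_m)$ is injective. Both sides have dimension $p^{4dm}$, so it is bijective.

**Step 2: for some open pro-$p$ subgroup $\Gamma\subset E^1$, the dimension of the coinvariants $\mathcal M_\Gamma$ is bounded independently of $m$.**

By Lemma 1 there is an integer $l_0$ such that every $x_i^{l_0}$ lies in the ideal generated by the $\mu_b-1$ with $b\in\mathcal O_F$. Fix a multiple $n$ of $f$ such that $l_1=dl_0p^n$ satisfies $l_1+2\le p^{2n}$. Put $\Gamma=E^1\cap(1+p^n\mathcal O_E)$, and let $m\ge n$.

For $\gamma\in\Gamma$, write $t(\gamma)\phi_0=j_\gamma\phi_0$ with $j_\gamma\in\mathcal O(X[p^m])$. If $v\in p^{-n}T$, then $(\gamma-1)v\in T$. So on $X[p^n]$ we have
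$$j_\gamma(v)=(v|(\gamma-1)v)=\mu_b(v),\qquad b=\operatorname{tr}_{E/F}(\theta(\bar\gamma-1)).$$
Taking $\bar\gamma=(1+b'\theta)/(1+b'\bar\theta)$ with $b'\in p^n\mathcal O_F$ gives $b\equiv\iota^2b'\pmod{p^{2n}}$. By (3), every $\mu_b|_{X[p^n]}$ with $b\in p^n\mathcal O_F$ arises in this way.

Now $\mu_{p^nb}-1=(\mu_b-1)^{p^n}$, and $p^{-n}T\to X[p^n]$ is faithfully flat. So the ideal of $\mathcal O(X[p^n])$ generated by the $j_\gamma-1$ contains every $x_i^{l_0p^n}$. Let $\mathfrak m$ be the maximal ideal of $\mathcal O(X[p^m])$. Using (2), we conclude that
$$\mathfrak m^{l_1}\subset(j_\gamma-1:\gamma\in\Gamma)+\mathfrak m^{l_1+2}.$$

The group $\Gamma$ acts trivially on $X[p^n]$, so $t(\gamma)x_i-x_i\in\mathfrak m^{l_1+2}$. Hence, for $g\in\mathfrak m^l$,
$$(t(\gamma)-1)(g\phi_0)\equiv(j_\gamma-1)g\phi_0\pmod{\mathfrak m^{l+l_1+1}\mathcal M}.$$
The last two displays give, for every $l\ge0$,
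$$\mathfrak m^{l+l_1}\mathcal M\subset\sum_\gamma(t(\gamma)-1)\mathcal M+\mathfrak m^{l+l_1+1}\mathcal M.$$
Since $\mathfrak m$ is nilpotent, $\mathcal M_\Gamma$ is a quotient of $\mathcal M/\mathfrak m^{l_1}\mathcal M$. Its dimension is at most $l_1^d$, which completes Step 2.

By Nakayama's lemma, $\mathcal M$ is generated over $\Gamma$ by $l_1^d$ elements. Step 1 now gives
$$\dim(\Theta\cap S_m)\le\dim\mathcal O(Q_m)^\Gamma=\dim\operatorname{End}_\Gamma(\mathcal M)\le l_1^d\,p^{2dm}.$$
This proves part 1.

## 6. Serre weights

Fix a presentation (1) with all $r_j\le p-2$.

**Lemma 4.** *Let $m_j$, for $j\in J$, be integers with $2-p\le m_j\le2p-2$ and $\sum_{j\in J} m_jp^j\equiv0\pmod{q+1}$. Then either all $m_j$ vanish or $\sum_{j\in J}m_j>0$.*

*Proof.* Put $m_{j+f}=-m_j$ and $B_i=(q+1)^{-1}\sum_{l=0}^{f-1}m_{i+l}p^l$. Since $p^f\equiv-1\pmod{q+1}$, the $B_i$ are integers. They satisfy $B_{i+f}=-B_i$ and $m_i=B_i-pB_{i+1}$.

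Put $c_j=-B_{j+1}$ for $j\in J$, and from now on index $J$ by $\mathbf Z/f$. Then
$$m_j=pc_j+s_{j-1}c_{j-1}$$
for suitable signs $s_j$. Considering the largest $|c_j|$ shows that all $|c_j|\le2$.

If $c_j<0$, then $s_{j-1}c_{j-1}\ge p|c_j|-p+2$. This forces $c_j=-1$ and $s_{j-1}c_{j-1}=2$. As no $c_i$ can equal $-2$, we get $c_{j-1}=2$ and $s_{j-1}=1$.

Now $\sum m_j=\sum(p+s_j)c_j$. Each negative term on the right is at least $-(p+1)$ and is preceded by a term equal to $2(p+1)$. So the sum is positive unless all $c_j$ vanish. ∎

We may choose $X$ with the signature given by (1), putting $\alpha_{j+f}=e-\alpha_j$. Enlarge $M$ to a lattice $M^+$ by replacing $M_{j+1}$ with $\varpi^{-1}M_{j+1}$ for each $j\in J$.

Since $\alpha_j\ge1$, we have $\mathsf VM^+\subset M$. Also $\mathsf F(\varpi^{-1}M_{j+1})=\varpi^{e-\alpha_{j+1}-1}M_{j+2}$. This lies in $M^+$, because $\alpha_{j+1}=e$ forces $j+1\in J$. So $M^+$ defines an isogeny from $X$.

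Its kernel $Z$ is $\mathcal O_E$-stable of order $p^f$, and $\operatorname{Lie}Z=\mathsf VM^+/\mathsf VM\simeq\bigoplus_{j\in J}\tau_j$. Therefore
$$\operatorname{gr}\mathcal O(Z^2)=\bigotimes_{j\in J}k[u_j,v_j]/(u_j^p,v_j^p),\tag{9}$$
where $u_j,v_j$ span the dual of the standard representation of $\mathrm{GL}_2(\mathcal O_E)$ through $\tau_j$.

Let $T^+\subset V$ be the preimage of $Z$. Consider the map
$$\Psi:S^*\to\mathcal O(T^+\times T^+),\qquad\Psi(\ell)(z)=\ell(U(z)\delta_0).$$
Choose $\ell_0$ with $\ell_0(\delta_0)=1$. Then $\Psi(\ell_0)$ is a unit.

For $z'\in T^2$, the operator $U(z')$ multiplies $\delta_0$ by a scalar. By (6), every ratio $\Psi(\ell)/\Psi(\ell_0)$ is therefore $T^2$-invariant, so it lies in $\mathcal O(Z^2)$. Again by (6), replacing $\ell$ with $\ell\circ U(z')$ multiplies $\Psi(\ell)$ by a scalar times the character $\langle z_1',z_2\rangle/\langle z_1,z_2'\rangle$. These characters span $\mathcal O(Z^2)$. Hence the image of $\Psi$ is exactly $\mathcal N=\mathcal O(Z^2)\Psi(\ell_0)$.

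Dualizing gives a subspace $\mathcal N^*\subset S$, namely the span of the coefficients of $U(z)\delta_0$. If $\Xi$ lifts $g$, then $\Xi U(z)\delta_0=U(gz)\Xi\delta_0$. So $\mathcal N^*$ is stable under $\mathrm{SL}_2(\mathcal O_F)$ and $t(\mathcal O_E^\times)$. The powers of the maximal ideal of $\mathcal O(Z^2)$ give it a stable increasing filtration. The associated graded space is the dual of (9), tensored with $k\delta_0$.

Consider the piece of multidegree $(n_j)$, where $0\le n_j\le2p-2$. For $a\in E^1$, the operator $t(a)$ lifts the scalar $a^{-1}$. By (5), it acts on this piece by
$$\prod_i\tau_i(a)^{-\alpha_i}\prod_{j\in J}\tau_j(a)^{-n_j}.$$
This agrees with $\xi^{-1}$ on $\Delta$ exactly when $\sum(n_j-r_j)p^j\equiv0\pmod{q+1}$. By Lemma 4, the only solution with $\sum n_j\le\sum r_j$ is $(n_j)=(r_j)$.

Take the $\xi^{-1}$-eigenspace of $\Delta$ in step $\sum r_j$ of the filtration. It maps isomorphically and equivariantly onto the piece of multidegree $(r_j)$. Since $r_j<p$, that piece is
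$$k\delta_0\otimes\bigotimes_{j\in J}(\mathrm{Sym}^{r_j}k^2)^{\tau_j}.$$
All of $E^1$ acts on it by $\xi^{-1}$, so the eigenspace lies in $\Theta$.

Finally, for $a\in\mathcal O_E^\times$, the operator $t(a)$ lifts $a^{-1}\operatorname{diag}(Na,1)$. By (1) and (5), $\xi(a)t(a)$ acts on the eigenspace as $\kappa(Na)$ times the natural action of $\operatorname{diag}(Na,1)$ on the symmetric powers. So the eigenspace is the required weight. This proves part 3.

## 7. The tensor induction

In this section $\operatorname{tr}=\operatorname{tr}_{F/\mathbf Q_p}$. For $y\in F^\times$, put
$$\mathcal P_y=\{v\in V(\mathcal O_{\mathbf C}):\ \mu_{yb}(v)=\varepsilon^{\operatorname{tr}b}\ \text{ for all }b\in F\},\qquad\mathcal P=\bigsqcup_y\mathcal P_y.$$
We have $a\mathcal P_y=\mathcal P_{y/Na}$ for $a\in E^\times$, and $g\mathcal P_y=\mathcal P_{y/\operatorname{rec}g}$ for $g\in\mathcal W$. Define a representation of $\mathcal W$ by
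$$W=\{\phi:\mathcal P\to k\ \mid\ \phi(av)=\xi'(a)^{-1}\phi(v)\},\qquad(g\phi)(v)=\phi(g^{-1}v).$$

**Step 1: $W$ is the tensor induction of $\rho'=\operatorname{Ind}_E^F\xi'$.**

By (4), $v\in\mathcal P_y$ if and only if $y\,v\bar v=\log\varepsilon$. The divisor of $\log\varepsilon$ on $\mathcal X_E$ is the sum of $2d$ distinct points $\infty_\jmath$, indexed by the embeddings $\jmath:E\to\mathbf C_p$.

A *CM type* is a set $\Sigma$ of such embeddings containing exactly one extension of each embedding of $F$. Since $H^0(\mathcal X_E,\mathcal O)=E$, a section lies in $\mathcal P$ exactly when its divisor is $\sum_{\jmath\in\Sigma}\infty_\jmath$ for a CM type $\Sigma$. Since $\deg\mathcal L=d$, each $\Sigma$ contributes exactly one free $E^\times$-orbit.

In particular, $\mathcal P_y$ is a finite union of $E^1$-orbits. It does not change if $\mathbf C$ is replaced by a larger complete algebraically closed field.

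Let $\mathcal L_1$ be the degree-one bundle on $\mathcal X_E$ attached to a Lubin–Tate group of $E$. Let $\mathcal T_\jmath$ be the $E^\times$-torsor of its sections with divisor $\infty_\jmath$. The group $\mathcal W$ permutes these torsors as it permutes the embeddings.

The stabilizer of $\jmath$ is the Weil group of $\jmath(E)$. An element $g$ of it acts on $\mathcal T_\jmath$ by $\chi_{\mathrm{LT}}(g)\varpi^{-\deg_Eg}$. By Lubin–Tate theory this is the reciprocity map of $E$; compare [Fa].

Let $\ell_\jmath$ be the line of functions on $\mathcal T_\jmath$ that transform by $\xi'^{-1}$. Then $\bigoplus_\jmath\ell_\jmath=\operatorname{Ind}_F^{\mathbf Q_p}\rho'$, and the conjugates of $\rho'$ are the planes $\ell_\jmath\oplus\ell_{\bar\jmath}$.

An isomorphism of isocrystals over $k$ gives a $\mathcal W$-equivariant isomorphism $\mathcal L_1^{\otimes d}\simeq\mathcal L$. Multiplication of sections then identifies
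$$W=\bigoplus_\Sigma\bigotimes_{\jmath\in\Sigma}\ell_\jmath=\bigotimes_{\{\jmath,\bar\jmath\}}(\ell_\jmath\oplus\ell_{\bar\jmath}),$$
with $\mathcal W$ permuting the factors. This is the tensor induction.

**Step 2: computing the colimit.**

Choose a $\mathbf Q_p$-basis $b_1,\dots,b_d$ of $F$ with $\operatorname{tr}b_1=1$ and $\operatorname{tr}b_i=0$ for $i\ge2$. Let $\mathfrak c$ be the lattice spanned by $b_2,\dots,b_d$. Fix $y$, and put $Y_i=\mu_{yb_i}-1$.

Apply Lemma 1 to the lattices $p^n\mathbf Z_pyb_1+p^{-m}y\mathfrak c$, and let $n\to\infty$. This gives
$$S^{p^{-m}y\mathfrak c}\simeq H^1_{(Y_1)}\big(R/(Y_2^{1/p^m},\dots,Y_d^{1/p^m})\big).$$
The transition map from $m$ to $m+1$ is multiplication on $S$ by $\prod_{i\ge2}Y_i^{(p-1)/p^{m+1}}$. On the right it therefore becomes the map induced by the natural surjection of rings. Hence
$$\varinjlim_mS^{p^{-m}y\mathfrak c}\simeq H^1_{(Y_1)}(R/\mathfrak a_y),\qquad\mathfrak a_y=(Y_2^{1/p^\infty},\dots,Y_d^{1/p^\infty}).\tag{10}$$

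The operator $t(a)$ carries this identification for $y$ to the one for $N(a)y$. Replacing $y$ by $yy_0$ with $y_0\in\mathbf Q_p^\times$ changes neither side. It multiplies the basis symbol $1/(Y_2\cdots Y_d)$ by $\omega(y_0)^{1-d}$. For $y_0=p$ this follows from the transition maps, and for units it follows from $(1+Y_i)^{y_0}-1=y_0Y_i+\cdots$.

Let $L_y$ be obtained from $R/\mathfrak a_y$ by completing $Y_1$-adically and inverting $Y_1$. It is a perfect Banach $\mathcal K$-algebra via $\varepsilon-1\mapsto Y_1$, so it is perfectoid.

The image of the completion in $L_y$ is $k+L_y^{\circ\circ}$, where $L_y^{\circ\circ}$ is the set of topologically nilpotent elements. Indeed, this image is open and perfect, so it contains $L_y^{\circ\circ}$. Conversely, the maximal ideal of $R/(\mathfrak a_y,Y_1)$ is nil by Lemma 1. So (10) equals $L_y/(k+L_y^{\circ\circ})$.

The group $\Delta$ has order prime to $p$ and acts trivially on $k$, while $\xi|_\Delta\ne1$. So we may replace this quotient by $L_y/L_y^{\circ\circ}$ when taking $\xi^{-1}$-eigenspaces of $E^1$. These eigenspaces commute with the colimit, because $E^1$ is topologically finitely generated and acts smoothly. Therefore
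$$\mathrm{Wh}(\Pi(\rho))\simeq\omega^{1-d}\otimes\big\{(s_y\in L_y/L_y^{\circ\circ})_y:\ s_{N(a)y}=\xi'(a)t(a)s_y\big\}.\tag{11}$$

**Step 3: evaluating at points.**

The continuous $\mathcal K$-algebra maps $L_y\to\mathbf C$ form the set $\mathcal P_y$. The algebra $L_y\widehat\otimes_{\mathcal K}\mathbf C$ is perfectoid, hence uniform [Scho]. By Step 1, all its rank-one points are $\mathbf C$-rational.

Evaluation therefore embeds it as a closed subalgebra of the continuous functions on the profinite set $\mathcal P_y$. This subalgebra separates points. By the nonarchimedean Stone–Weierstrass theorem, it is all of $C^0(\mathcal P_y,\mathbf C)$.

Almost purity for the extensions of $\mathcal K$ [Scho] gives, by the usual trace argument,
$$(L_y\widehat\otimes\mathbf C)^H=L_y,\qquad H^1_{\mathrm{cont}}\big(H,(L_y\widehat\otimes\mathbf C)^{\circ\circ}\big)=0.$$
It follows that
$$L_y/L_y^{\circ\circ}=C^0(\mathcal P_y,\mathbf C/\mathfrak m_{\mathbf C})^H.\tag{12}$$

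So the families in (11) are the $H$-equivariant functions $s:\mathcal P\to\mathbf C/\mathfrak m_{\mathbf C}$ with $s(av)=\xi'(a)^{-1}s(v)$. These form $\mathrm{Kir}(W)$.

It remains to compare the actions. The element $n(b)$ acts by $\varepsilon^{\operatorname{tr}b}$, by the definition of $\mathcal P_y$. If $\operatorname{rec}g=y_0$ and $v\in\mathcal P_y$, then $g^{-1}v\in\mathcal P_{yy_0}$ and
$$s_{yy_0}(v)=g\big(s_{yy_0}(g^{-1}v)\big).$$
So $\operatorname{diag}(y_0,1)$ acts on the families as $g$ does on $\mathrm{Kir}(W)$. Thus $\mathrm{Wh}(\Pi(\rho))\simeq\mathrm{Kir}(\omega^{1-d}\otimes W)$.

Finally, $\rho'$ is the twist of $\rho$ by an unramified character sending $\varpi$ to a square root of $c$. With Step 1, this proves part 4.

## 8. The case F = Qₚ

There are now two CM types, so $\mathcal P$ consists of two $E^\times$-orbits. Every $\mathcal P_y$ is nonempty, because $\operatorname{rec}$ is onto. Since the norms have index two, $\mathcal P_1$ is a single $E^1$-orbit.

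By (12), $\Theta=(\ell\otimes\mathbf C/\mathfrak m_{\mathbf C})^H$ for an $H$-stable line $\ell\subset W=\rho'$. By Hilbert 90 and almost purity, this is the quotient of the normed $\mathcal K$-line $D=(\ell\otimes\mathbf C)^H$ by its open unit ball.

Since $\rho'$ is irreducible and $\mathcal W/H$ is abelian, $H$ acts nontrivially on $\ell$. So $D$ has no element of norm one. The matrix $\operatorname{diag}(p^2,1)$ raises norms to the power $p^2$. A nonzero subrepresentation of $\Theta$ therefore contains elements of arbitrarily large norm. It is also an $\mathcal O_{\mathcal K}$-submodule, because it is stable under all $\varepsilon^b$. Hence $\Theta$ is irreducible, and $\Pi(\rho)|_{G^+}$ has length two.

Write $\rho=\rho(r,\chi)=\operatorname{ind}(\omega_2^{r+1})\otimes\chi$. We have $\rho(p-1,\chi)\simeq\rho(0,\chi)$ and, by [Br], $\pi(p-1,0,\chi)\simeq\pi(0,0,\chi)$. So we may assume $r\le p-2$.

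The central character of $\Pi(\rho)$ is $\omega^r\chi^2$. By part 3, $\Pi(\rho)$ contains the weight $\mathrm{Sym}^rk^2\otimes(\chi\circ\det)$. The multiplicity space of this weight is finite-dimensional, so it contains an eigenvector of the spherical Hecke operator. By [BL], a nonzero eigenvalue would produce a non-supersingular irreducible subrepresentation, contrary to part 2.

We therefore get a nonzero map $\pi(r,0,\chi)\to\Pi(\rho)$. It is injective, because its source is irreducible [Br]. Restricted to $G^+$, the source is the direct sum of two nonzero subrepresentations, coming from the even and odd vertices of the tree. Comparing lengths shows that the map is an isomorphism. This proves part 5 and completes the proof of the Theorem. ∎

## References

* [BBM] P. Berthelot, L. Breen, W. Messing, *Théorie de Dieudonné cristalline II*, Lecture Notes in Math. 930.
* [BDJ] K. Buzzard, F. Diamond, F. Jarvis, *On Serre's conjecture for mod ℓ Galois representations over totally real fields*, Duke Math. J. 155 (2010).
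* [Be] L. Berger, *Représentations supersingulières de GL₂(Qₚ) et (φ,Γ)-modules*, arXiv:0809.0402.
* [BHHMS1] C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, *Gelfand–Kirillov dimension and mod p cohomology for GL₂*, Invent. Math. 234 (2023).
* [BHHMS2] The same authors, *Conjectures and results on modular representations of GLₙ(K) for a p-adic field K*, arXiv:2102.06188.
* [BHHMS3] The same authors, *Multivariable $(\varphi,\mathcal O_K^\times)$-modules and local-global compatibility*, arXiv:2211.00438.
* [B+] C. Breuil, F. Herzig, Y. Hu, K. Kozioł, S. Morra, B. Schraen, S. W. Shin, *To be or not to be local*, arXiv:2606.28818.
* [BL] L. Barthel, R. Livné, *Irreducible modular representations of GL₂ of a local field*, Duke Math. J. 75 (1994).
* [BP] C. Breuil, V. Paškūnas, *Towards a modulo p Langlands correspondence for GL₂*, Mem. Amer. Math. Soc. 216 (2012).
* [Br] C. Breuil, *Sur quelques représentations modulaires et p-adiques de GL₂(Qₚ), I*, Compositio Math. 138 (2003).
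* [BV] L. Berger, M. Vienney, *Irreducible modular representations of the Borel subgroup of GL₂(Qₚ)*, arXiv:1202.3609.
* [Co] P. Colmez, *(φ,Γ)-modules et représentations du mirabolique de GL₂(Qₚ)* and *Représentations de GL₂(Qₚ) et (φ,Γ)-modules*, Astérisque 330 (2010).
* [DLLM] A. Dotto, D. Le, B. V. Le Hung, S. Morra, *A note on finite length for GL₂*, arXiv:2611.20896.
* [Fa] L. Fargues, *Simple connexité des fibres d'une application d'Abel–Jacobi et corps de classes local*, Ann. Sci. Éc. Norm. Supér. 53 (2020).
* [FF] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge p-adique*, Astérisque 406 (2018).
* [JL] H. Jacquet, R. Langlands, *Automorphic forms on GL(2)*, Lecture Notes in Math. 114.
* [Mu] D. Mumford, *On the equations defining abelian varieties I*, Invent. Math. 1 (1966).
* [Pa] V. Paškūnas, *Coefficient systems and supersingular representations of GL₂(F)*, Mém. Soc. Math. Fr. 99 (2004).
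* [Sche] M. Schein, *Weights in Serre's conjecture for Hilbert modular forms: the ramified case*, Israel J. Math. 166 (2008).
* [Scho] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).
* [Sh] S. W. Shin, *Abelian varieties and Weil representations*, Algebra Number Theory 6 (2012).
* [So] R. Sorgdrager, *Gelfand–Kirillov bound for p-adic Banach representations with infinitesimal character for GL₂ and quaternion units*, arXiv:2602.08856.
* [St] R. Steinberg, *Lectures on Chevalley groups*, Yale University, 1968.
* [SW] P. Scholze, J. Weinstein, *Moduli of p-divisible groups*, Camb. J. Math. 1 (2013).
* [Zh] J. Zhao, with an appendix by Y. Hu, *Ramified tori and Gelfand–Kirillov dimension of mod p representations*, arXiv:2611.04350.
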